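\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\U}{{\rm U}}
\newcommand{\uu}{{\rm u}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RInd}{RInd}
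\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Cohomology of small quantum supergroups]
{Cohomology rings of small quantum general linear supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cohomology ring of the small quantum supergroup of $\gl_{m|n}$ is
determined for all $m$ and $n$ and every root of unity of odd order
$l\ge 3$. It is the coordinate ring of a transversal slice in a
nilpotent orbit closure of $\gl_{m+(l-1)n}$, and we give a
presentation of it by four matrices and five relations. This is the
super counterpart of the theorem of Ginzburg and Kumar. The same
presentation is shown to describe the cohomology ring of the first
Frobenius kernel of $\GL(m|n)$ in every odd characteristic. The proof
combines resolutions by Kac modules with Bott-Borel-Weil theory for
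the even subalgebra.
\end{abstract}

\maketitle

\section{Introduction}

We use the theory of induced representations to compute the
cohomology of the quantum general linear supergroup at a root of
unity. For ordinary quantum groups this theory is due to Andersen,
Polo and Wen \cite{APW}. Zhang \cite{Z04} extended it to
$\U_q(\gl_{m|n})$ with $q$ an indeterminate. By a reduction to the
even subalgebra he obtained a Bott-Borel-Weil theorem in which the
cohomology groups are dual Kac modules. One of the chief applications
of the ordinary theory, however, concerns roots of unity. Ginzburg
and Kumar \cite{GK} proved that, when the order of $q$ exceeds the
Coxeter number, the cohomology ring of the small quantum group is the
coordinate ring of the nilpotent cone. The corresponding result for
Frobenius kernels is due to Friedlander and Parshall \cite{FP} and to
Andersen and Jantzen \cite{AJ}, and roots of unity of small order are
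treated in \cite{BNPP}. These theorems underlie the geometric study
of representations through support varieties.

To our knowledge the cohomology ring has not been determined for the
general linear supergroup, in either setting, beyond very small
ranks. Finite generation is proved in \cite{AAPW} for small quantum
supergroups, and in \cite{Dr13, Dr16} for Frobenius kernels. The work
closest to ours is that of Drupieski and Kujawa \cite{DK}. Using
extension classes constructed in \cite{Dr16}, they showed that the
spectrum of the cohomology ring of a Frobenius kernel of $\GL(m|n)$
admits a finite surjective morphism onto an explicit variety of
matrices. A geometric approach to representations of quantum
supergroups at roots of unity is developed in \cite{TY}, and
\cite{GN} surveys cohomology of Lie superalgebras. The argument of
\cite{GK} does not carry over directly. It rests on the fact that the
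Borel part of the small quantum group has a polynomial ring as its
cohomology, and this fails already for $\gl_{1|1}\oplus\gl_{1|1}$
with its odd parts taken together, or for $\gl_{2|2}$.

Let $\uu$ be the small quantum supergroup of $\gl_{m|n}$ at a root of
unity of odd order $l\ge3$. We prove in Theorem \ref{main} that
$H^*(\uu,\C)$ is the commutative algebra generated by the entries of
an $m\times m$ matrix $x$ and an $n\times n$ matrix $y$ of degree
$2$, and of an $n\times m$ matrix $A$ and an $m\times n$ matrix $B$
of degree $l$, with the defining relations
\begin{equation}\label{relations}
\begin{gathered}
Ax=yA,\qquad xB=By,\qquad BA=x^l,\qquad AB=y^l,\\
\det(1-sx)=\det(1-sy).
\end{gathered}
\end{equation}
Here $s$ is an indeterminate. No lower bound on $l$ in terms of $m$
and $n$ is needed. The algebra is a normal domain, namely the
coordinate ring of a transversal slice in a nilpotent orbit closure
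of $\gl_{m+(l-1)n}$. For $n=0$ and $l>m$ it is the ring found in
\cite{GK}, and for $m=n=1$ it is the Kleinian singularity of type
$A_{l-1}$. In Theorem \ref{modular} we show that \eqref{relations},
with $l=p$, also presents the cohomology ring of the first Frobenius
kernel of $\GL(m|n)$ in every odd characteristic $p$. The four matrix
equations are those which occur in \cite{DK}.

Our method is to resolve the trivial module by Kac modules and by
dual Kac modules, and to apply Bott-Borel-Weil theory for the even
subalgebra to their tensor products with Frobenius twists. All terms
turn out to have the same parity, so no cancellation occurs. This
gives the dimensions of all extension groups between twisted tensor
modules, and it shows that restriction from a large rank to a smaller
one is surjective. In large rank the dimensions are evaluated with a
Heisenberg algebra, and generators can then be recognized. Several
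ingredients are borrowed. The resolution is modelled on \cite{CKL},
the parity argument on \cite{CPS}, and the link between Frobenius
twists and ribbon tableaux on \cite{LLT, LT}. The count in large rank
parallels the computations for polynomial functors in
\cite{FFSS, Dr16}, and the slices are those of \cite{MV}. We do not
treat even $l$ or other series of superalgebras, and we do not
determine the cohomology of general line bundles at roots of unity.

Section \ref{Prelim} fixes the notation and collects the facts about
quantum supergroups which we need. Section \ref{Slices} studies the
scheme defined by \eqref{relations}. Section \ref{Induction} computes
extension groups between Frobenius twists by means of Kac modules. In
Section \ref{GKT} we find the generators in large rank, and then
prove the two main theorems.

\section{Preliminaries}\label{Prelim}

\subsection{The general linear supergroup and its quantization}
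We work in two settings simultaneously.
\begin{itemize}
\item[(Q)] The field is $\kk=\C$, and $q$ is a primitive $l$-th root
of unity with $l\ge3$ odd. We write $\U$ for the specialization at
$q$ of the divided power form of $\U_q(\gl_{m|n})$, with the central
elements $K_a^l$ set equal to $1$. The generators and the Hopf
structure are those of \cite{Z04}. The small quantum supergroup $\uu$
is the sub-superalgebra generated by the $E_{a,a+1}$, $E_{a+1,a}$ and
$K_a$.
\item[(M)] The field $\kk$ is algebraically closed of characteristic
$p\ge3$, and $l=p$. We write $\U$ for the superalgebra of
distributions of $\GL(m|n)$, and $\uu$ for the restricted enveloping
superalgebra of $\gl_{m|n}$. Its modules are those of the first
Frobenius kernel.
\end{itemize}
Put $H=H_{m,n}=H^*(\uu,\kk)$. Since $\uu$ is a Hopf superalgebra, $H$
is graded commutative in the super sense. In particular, classes
whose parity agrees with their degree modulo $2$ commute with each
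other.

The \emph{level} of a weight $\sum_{a=1}^{m+n}c_a\epsilon_a$,
$c_a\in\Z$, is the sum of its last $n$ coordinates. A $\U$-module
will always be finite dimensional and a sum of such weight spaces,
the parity of a weight vector being that of its level. In (M) these
are the modules of the supergroup \cite{BrK}. Let
$G_0=\GL(V)\times\GL(W)$, where $\dim V=m$ and $\dim W=n$. The indices
$a\le m$ label a basis of $V$, and the others a basis of $W$.

Let $\U_0$ be the subalgebra corresponding to $\gl_m\oplus\gl_n$, and
let $\uu_0$ be its small subalgebra. Adjoining $E_{m,m+1}$ or
$E_{m+1,m}$ to $\U_0$ gives $\U_{+}$ or $\U_{-}$ respectively. Let
$E_{ab}$, $a\ne b$, be the root vectors of \cite{Z93, Z04}, or the
matrix units in case (M). We use the following facts
\cite{Z93, ElK, BrK}.
\begin{itemize}
\item[(a)] The ordered square-free products of the $E_{ab}$ with
$a\le m<b$ span a subalgebra $\Lambda_+$, and those of the $E_{ba}$
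span a subalgebra $\Lambda_-$. These products are linearly
independent. Multiplying $\Lambda_-$, $\U_0$ and $\Lambda_+$ in any
order identifies their tensor product with $\U$. The same holds for
$\uu$ with $\uu_0$ in place of $\U_0$.
\item[(b)] For $a\le m<b$, the elements $E_{ab}$, $E_{ba}$ and the
Cartan generators with indices $a,b$ satisfy the relations of the
algebra for $\gl_{1|1}$. If $a<c<d<b$, they super-commute with the
corresponding elements for $c,d$.
\item[(c)] In (Q), omit the relations $K_a^l=1$ from the
presentation of $\uu$. The resulting algebra $\hat\uu$ is free over
the central subalgebra $\C[K_1^{\pm l},\dots,K_{m+n}^{\pm l}]$, and
(b) holds in it. This follows from its triangular decomposition; see
also \cite{He}.
\end{itemize}

\subsection{The even subalgebra}\label{even}
We also write $V$ and $W$ for the natural $\U_0$-modules, and $S^k$,
$\wedge^k$ for (quantum) symmetric and exterior powers. Let $\kappa$
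and $\nu$ be partitions with at most $m$ and $n$ rows. Denote by
$\Delta(\kappa,\nu)$ and $\nabla(\kappa,\nu)$ the Weyl module and the
dual Weyl module of $\U_0$ with highest weight
$(-\kappa_m,\dots,-\kappa_1\,|\,\nu_1,\dots,\nu_n)$. The following is
standard; see \cite{APW, PW, Do98} for (Q) and \cite{Ja} for (M).

The space $\Ext^i_{\U_0}(\Delta(\kappa,\nu),\nabla(\kappa',\nu'))$ is
one dimensional if $i=0$ and the labels agree, and is zero otherwise.
Derived induction $\RInd$ from the negative Borel subalgebra satisfies
the tensor identity. For dominant $\mu$, the complex $\RInd(\mu)$ is
the dual Weyl module, placed in degree $0$. If $\gamma$ is a simple
root and $0\le\langle\mu+\rho_0,\gamma^\vee\rangle\le l$, then
\begin{equation}\label{rankone}
\RInd(s_\gamma\cdot\mu)\cong\RInd(\mu)[-1],
\end{equation}
and both sides vanish if $\langle\mu+\rho_0,\gamma^\vee\rangle=0$.
Here $\rho_0$ is the half sum of the even positive roots. The
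subalgebra $\uu_0$ is normal in $\U_0$, and the $\U_0$-modules on
which it acts trivially are the Frobenius twists $T^{[1]}$ of
$G_0$-modules $T$. In (Q) there are enough finite dimensional
projective $\U_0$-modules, and they are projective over $\uu_0$.

\subsection{The odd part and the Frobenius twist}

\begin{lemma}\label{koszul}
There is a subalgebra $\cE=\bigoplus_i\cE^i$ of $\uu$, graded by
level and stable under the adjoint action of $\U_0$, such that
$\U_-=\cE\otimes\U_0$. It is a Koszul algebra. The $\U_0$-module
$\Gamma^i=\Tor_i^{\cE}(\kk,\kk)$ has a filtration with factors
$\Delta(\lambda,\lambda)$, one for each partition $\lambda$ of $i$
with at most $\min(m,n)$ rows.
\end{lemma}

\begin{proof}
In (M), take the exterior algebra $\cE=\Lambda_-$. Then $\Gamma^i$ is
the $i$-th divided power of $V^*\otimes W$, and the filtration is the
Cauchy filtration \cite{ABW}.

In (Q), the projection $\U_-\to\U_0$ onto level zero is a Hopf map.
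Let $\cE$ be its algebra of right coinvariants. By \cite{Ra}, $\cE$
is stable under the adjoint action, and $\U_-=\cE\otimes\U_0$. Hence
$\cE$ has the character of the exterior algebra of $V^*\otimes W$.
Since $E_{m+1,m}\in\cE^1$, the subalgebra generated by $\cE^1$
generates $\U_-$ together with $\U_0$, and so it equals $\cE$. The
character shows that $\cE^1\cong V^*\otimes W$. This module is simple
over $\uu_0$, so $\cE\subset\uu$.

As $l\ge3$, the module $\cE^1\otimes\cE^1$ is a direct sum of
pairwise non-isomorphic simple modules, obtained from $S^2$ or
$\wedge^2$ on each of the two factors. The character of $\cE^2$
therefore forces the space of quadratic relations to be
\[
(S^2V^*\otimes S^2W)\oplus(\wedge^2V^*\otimes\wedge^2W).
\]
These relations define the quadratic dual of the algebra of quantum
$m\times n$ matrices. The latter has a PBW basis and is thus Koszul,
and its quadratic dual has dimension $2^{mn}=\dim\cE$. Hence $\cE$ is
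this quadratic dual, and $\Gamma^i$ is dual to the degree $i$ part of
the quantum matrix algebra. The filtration is the quantum Cauchy
filtration \cite{HH, Do98}.
\end{proof}

\begin{lemma}\label{LHS}
The subalgebra $\uu$ is normal in $\U$, and the $\U$-modules on which
it acts trivially are the Frobenius twists $T^{[1]}$ of
$G_0$-modules. The group $G_0$ acts on $H$ by algebra automorphisms,
and there is a spectral sequence
\[
\Ext^i_{G_0}(T,T'\otimes H^j)\Longrightarrow
\Ext^{i+j}_{\U}(T^{[1]},T'^{[1]}).
\]
In case (Q) it reduces to isomorphisms
$\Ext^d_\U(T^{[1]},T'^{[1]})\cong\Hom_{G_0}(T,T'\otimes H^d)$.
\end{lemma}

\begin{proof}
In (M) this is the Lyndon-Hochschild-Serre spectral sequence of the
Frobenius kernel. Consider (Q). The construction of $\cE$ applies
also to $\U_+$. The two resulting subalgebras and $\uu_0$ generate
$\uu$, and each of them is stable under the adjoint action of $\U_0$.
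Since $\U=\U_0\uu$, the subalgebra $\uu$ is normal. By (a),
$\U=\U_0\otimes_{\uu_0}\uu$, so the quotient of $\U$ by $\uu$ is that
of $\U_0$ by $\uu_0$.

If $P_0$ is a projective $\U_0$-module, then $\U\otimes_{\U_0}P_0$ is
projective over $\U$. Its restriction $\uu\otimes_{\uu_0}P_0$ to
$\uu$ is projective as well. Let $P_\bullet$ be a resolution of $\C$
by such modules. Then $\Hom_\uu(P_\bullet,\C)$ is a complex of
$G_0$-modules which computes $H$, and
\[
\Hom_\U(P_\bullet\otimes T^{[1]},T'^{[1]})
=\Hom_{G_0}\bigl(T,T'\otimes\Hom_\uu(P_\bullet,\C)\bigr).
\]
The isomorphisms follow from complete reducibility for $G_0$. The
product of $H$ is induced by a $\U$-linear chain map
$P_\bullet\to P_\bullet\otimes P_\bullet$, so it is equivariant.
\end{proof}

An element of $\Hom_{G_0}(T,T'\otimes H)$ will be called a
\emph{covariant of type} $(T,T')$, and regarded as a matrix with
entries in $H$.

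Let $m'\le m$ and $n'\le n$. Call an index $a$ \emph{inner} if
$m-m'<a\le m+n'$, and \emph{outer} otherwise. The generators with
inner indices give the algebras $\U'\subset\U$ and $\uu'\subset\uu$
of $\gl_{m'|n'}$. The restriction map $\res:H_{m,n}\to H_{m',n'}$ is
equivariant for $\GL_{m'}\times\GL_{n'}$. It kills every weight
vector whose weight has a non-zero outer coordinate. For a
$\U$-module $M$, let $\pi M$ be the sum of the weight spaces whose
outer coordinates all vanish. Then $\pi$ is an exact functor to
$\U'$-modules. On covariants it acts by keeping the entries with
inner indices and applying $\res$ to them.

\section{Slices in Nilpotent Orbit Closures}\label{Slices}

\begin{definition}
Let $\cP$ be the polynomial ring over $\kk$ in the entries of
$x\in\End V$, $y\in\End W$, $A\in\Hom(V,W)$ and $B\in\Hom(W,V)$. The
entries of $x,y$ have degree $2$ and those of $A,B$ have degree $l$.
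Let $J$ be the ideal of the relations \eqref{relations}. Put
$R=R_{m,n}=\cP/J$ and $X=X_{m,n}=\Spec R$.
\end{definition}

The definition is symmetric in $V$ and $W$. In this section we assume
that $m\ge n$, and put $h=m-n$.

For $n=0$ we obtain the scheme $\cN_m$ of $m\times m$ matrices $z$
with $z^l=0$ and $\det(1-sz)=1$. This scheme is reduced, by Weyman
\cite{We} in characteristic zero and by Muthiah, Weekes and Yacobi
\cite{MWY} in general. It is the closure of the conjugacy class in
which all Jordan blocks, with at most one exception, have size $l$.
Such closures are normal \cite{KP, Do90}, and their coordinate rings
have good filtrations \cite{Do90}. Write
$h=h_0+\dots+h_{l-1}$, where $h_j$ is the number of integers in
$[0,h-1]$ congruent to $j$ modulo $l$. The dense class in $\cN_h$ is
the Richardson class of the Levi subgroup $L=\prod_j\GL_{h_j}$. Hence
$\dim\cN_h=h^2-\sum_j h_j^2$, and by \cite{BoK} there is an isomorphism
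of $\GL_h$-modules
\begin{equation}\label{richardson}
\C[\cN_h]\cong\C[\GL_h/L].
\end{equation}

\subsection{The slice}
Put $M=m+(l-1)n$ and $\kk^M=V\oplus W_1\oplus\dots\oplus W_{l-1}$,
where each $W_i$ is a copy of $W$. Write $w_i$ for the copy of
$w\in W$ in $W_i$. Following \cite{MV}, let $\cS\subset\gl_M$ be the
affine space of the operators $z$ given by
\begin{gather*}
zv=xv+(Av)_1\quad(v\in V),\qquad zw_i=w_{i+1}\quad(i<l-1),\\
zw_{l-1}=-Bw+\sum_{i=1}^{l-1}(D_iw)_i,
\end{gather*}
with $x,A,B$ and $D_i\in\End W$ arbitrary. Its origin $z_0$ is
nilpotent, with $n$ Jordan blocks of size $l-1$ and $m$ of size $1$.

\begin{proposition}\label{slice}
There is a $G_0$-equivariant isomorphism of schemes
$X\cong\cS\cap\cN_M$. The ring $R$ is a normal domain.
\end{proposition}

\begin{proof}
We work over an arbitrary commutative $\kk$-algebra. Let $s$ act by
$z$. The resulting module is generated by $V\oplus W_1$, with the
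matrix of relations
\[
P=\begin{pmatrix}s-x&B\\-A&D\end{pmatrix},\qquad
D=s^{l-1}-\sum_i D_is^{i-1}.
\]
Thus $z^l=0$ if and only if $Q=s^lP^{-1}$, which is a Laurent series
in $s^{-1}$, is a polynomial. Put $\Sigma=D+A(s-x)^{-1}B$. Three of
the blocks of $Q$ are
\begin{gather*}
Q_{22}=s^l\Sigma^{-1}=s+O(1),\qquad
Q_{12}=-(s-x)^{-1}BQ_{22}=-B+O(s^{-1}),\\
Q_{21}=Q_{22}A(s-x)^{-1}=A+O(s^{-1}).
\end{gather*}
So $z^l=0$ if and only if there are a matrix $y$ and a polynomial
matrix $C$, necessarily unique, such that
\[
\begin{pmatrix}s-x&B\\-A&D\end{pmatrix}
\begin{pmatrix}C&-B\\A&s-y\end{pmatrix}=s^l.
\]
The diagonal blocks of this equation say that $BA=x^l$, $AB=y^l$,
$C=\sum_j x^js^{l-1-j}$ and $D=\sum_j y^js^{l-1-j}$. The other two blocks
then say that $xB=By$ and $Ax=yA$. In this situation the
characteristic polynomial of $z$ is
\[
\det P=\det(s-x)\det\Sigma=s^M\det(1-x/s)\,\det(1-y/s)^{-1}.
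\]
This proves the first assertion.

An element of the centralizer of $z_0$ is determined by its
components $V\to V$, $W_1\to V$, $V\to W_{l-1}$ and $W_1\to W_i$, and
these are arbitrary. The trace form pairs them perfectly with $x$,
$A$, $B$ and the $D_i$. Hence the conjugation map
$\GL_M\times\cS\to\gl_M$ is smooth at $(1,z_0)$. Combining
dilations of $\gl_M$ with conjugation by a suitable one-parameter
subgroup gives an action of $\kk^\times$ on $\cS$, with the positive
weights $2,l,l,2(l-i)$ on $x,A,B,D_i$. It contracts $\cS$ to $z_0$,
so the conjugation map is smooth everywhere. Consequently
$\GL_M\times X\to\cN_M$ is smooth, and $X$ is normal. It is connected
because $R$ is positively graded.
\end{proof}

We have $R_{1,1}=\kk[t,\alpha,\beta]/(\alpha\beta-t^l)$. Taking
direct sums of matrices embeds $Y=\cN_h\times(X_{1,1})^n$ in $X$. We
place $\cN_h$ on the first $h$ indices, and the $j$-th copy of
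$X_{1,1}$ on the two indices
\[
j^-=m+1-j,\qquad j^+=m+j\qquad(1\le j\le n).
\]

\begin{lemma}\label{dense}
The set $G_0Y$ is dense in $X$, and $\dim X=m^2+n^2-\sum_jh_j^2$.
\end{lemma}

\begin{proof}
Consider the non-empty open subset on which $y$ has $n$ distinct
non-zero eigenvalues. There $AB$ is invertible, so $V$ is the direct
sum of the $x$-stable subspaces $\ker A$ and $\operatorname{im}B$. On
$\ker A$ we have $x^l=BA=0$, while $B$ identifies $y$ with the
restriction of $x$ to $\operatorname{im}B$. Diagonalizing $y$ moves
the point into $Y$. The resulting decompositions of $V$ and $W$ are
unique up to order, and their stabilizer has dimension $h^2+2n$.
Hence $\dim X=m^2+n^2-(h^2+2n)+\dim Y$, and $\dim Y=\dim\cN_h+2n$.
\end{proof}

\subsection{Positive characteristic}
The next lemma is needed only for case (M).

\begin{lemma}\label{goodfilt}
Let $\kk$ have characteristic $p=l$.
\begin{enumerate}
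\item Each $R^d$ has a good filtration over $G_0$, and it has the
same character as its counterpart over $\C$.
\item Every covariant of $R$ with values in $\kk$, $\End V$,
$\End W$, $\Hom(V,W)$ or $\Hom(W,V)$ lifts to a covariant of $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $\cS$ is the zero locus of a $G_0$-equivariant affine
linear map from $\gl_M$ onto a module $E$. This module is a direct
sum of copies of $\End W$, $\Hom(V,W)$ and $\Hom(W,V)$. Since
$\GL_M\times\cS\to\gl_M$ is flat and $\cN_M$ is stable under
conjugation, the Koszul complex $\wedge^\bullet E^*\otimes\kk[\cN_M]$
is a resolution of $R$. Good filtrations are preserved by restriction
to Levi subgroups and by tensor products \cite[II.4]{Ja}. Together
with the Cauchy filtrations of exterior powers \cite{ABW}, this shows
that all terms of the complex have good filtrations over $G_0$. Good
filtrations pass to cokernels of injections and to direct summands,
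so every $R^d$ has one.

Let $R_\Z$ be the ring defined by \eqref{relations} over $\Z$. Then
$R$ maps onto $(R_\Z/\text{torsion})\otimes\kk$, which has the graded
character of $R_\Z\otimes\C$. By Lemma \ref{dense} the two rings have
the same Krull dimension. As $R$ is a domain, the map is an
isomorphism.

(2) Let $Z$ be the polynomial ring generated by the coefficients of
the characteristic polynomial $\chi$ of $y$, and put $e=\min(h,l)$.
At a generic point of $Y$ the minimal polynomials of $x$ and $y$ are
$s^e\chi(s)$ and $\chi(s)$. Hence in every characteristic the
families
\[
1;\qquad x^j\ (j<n+e);\qquad y^j\ (j<n);\qquad y^jA\ (j<n);\qquad
By^j\ (j<n)
\]
are linearly independent over $Z$. Over $\C$, the first fundamental
theorem of invariant theory says that the covariants in question are
spanned by words in $x,y,A,B$ multiplied by traces of words. By
\eqref{relations}, the above families therefore span them over $Z$.
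By (1), the dimension of each graded space of covariants is
independent of the characteristic. So the families span in
characteristic $p$ as well.
\end{proof}

\section{Induced Modules and Frobenius Twists}\label{Induction}

In this section $m$ and $n$ are arbitrary, and we work in either
setting. An object of a derived category is said to be \emph{built
from} a finite list of objects if it is obtained from them by
successive extensions, each member of the list being used once.

\subsection{Kac modules}
Inflate a $\U_0$-module $M$ to $\U_+$, and put
$K(M)=\U\otimes_{\U_+}M=\cE\otimes M$. The functor $K$ is exact, and
$K(M)\otimes T^{[1]}\cong K(M\otimes T^{[1]})$ by the tensor
identity. Let $K(\kappa,\nu)=K(\Delta(\kappa,\nu))$. We denote by
$\vee$ the contravariant duality, which preserves characters, so that
$K(\kappa,\nu)^\vee$ is a dual Kac module.

\begin{lemma}\label{kac}
\begin{enumerate}
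\item The space $\Ext^i_\U(K(\kappa,\nu),K(\kappa',\nu')^\vee)$ is
one dimensional if $i=0$ and the labels agree, and is zero otherwise.
\item If $\kappa$ and $\nu$ have at most $m'$ and $n'$ rows, then
$\pi K(\kappa,\nu)$ is the Kac module of $\U'$ with the same label.
Otherwise it is zero.
\item There is an exact sequence of $\U$-modules
\[
\cdots\to K(\Gamma^2)\to K(\Gamma^1)\to K(\Gamma^0)\to\kk\to0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (a), the restriction of $K(M')^\vee$ to $\U_+$ is coinduced
from the $\U_0$-module $M'^\vee$. Two applications of Frobenius
reciprocity give
$\Ext^i_\U(K(M),K(M')^\vee)=\Ext^i_{\U_0}(M,M'^\vee)$.

(2) Subtracting a simple root from a weight cannot increase the sum
of its first $m-m'$ coordinates, and cannot decrease the sum of its
last $n-n'$ coordinates. It changes one of these sums unless the root
belongs to $\gl_{m'|n'}$. For the highest weight of $K(\kappa,\nu)$
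the two sums are $\le0$ and $\ge0$ respectively. So
$\pi K(\kappa,\nu)=0$ unless both vanish, and then it is generated
over $\U'$ by the highest weight vector. In the latter case it is a
quotient of the Kac module of $\U'$. The stability of Schur
polynomials shows that the two have the same character.

(3) We lift the minimal graded free resolution of $\kk$ over $\cE$.
Suppose that it has been lifted as far as $K(\Gamma^{i-1})$, and let
$\Omega\subset K(\Gamma^{i-1})$ be the kernel. Since $\cE$ is Koszul,
$\Omega$ is generated over $\cE$ by its component of lowest level,
which is $\Gamma^i$. The generator $E_{m,m+1}$ lowers the level and
therefore kills this component. Frobenius reciprocity gives a
surjection $K(\Gamma^i)\to\Omega$.
\end{proof}

\subsection{Tensor products with Frobenius twists}
Let $\nu$ be a partition with at most $n$ rows, and put
$w_i=\nu_i+n-i$. A \emph{$k$-move} adds $l$ to $k$ of the numbers
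$w_i$, in such a way that the resulting $n$ numbers are distinct.
Arranged in decreasing order, they correspond to a new partition. The
\emph{spin} of the move is the number of inversions removed in this
rearrangement. Moves on partitions with at most $m$ rows are defined
likewise.

A $1$-move adds a ribbon (rim hook) of length $l$, and its spin is
the number of rows of the ribbon minus one. Shifting the chosen
numbers one at a time, beginning with the largest, splits a $k$-move
into $1$-moves with the same total spin. It is well known that the
parity of the total spin of a sequence of ribbons depends only on the
initial and the final partition. Thus there is a function $\sigma$
from partitions to $\Z/2\Z$ such that every sequence of moves from
$\nu$ to $\nu'$ has total spin congruent to
$\sigma(\nu')-\sigma(\nu)$.

\begin{lemma}\label{ribbon}
The module $\Delta(\kappa,\nu)\otimes(\wedge^kW)^{[1]}$ is built from
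the objects $\Delta(\kappa,\nu')[i]$, one for each $k$-move from
$\nu$ to some $\nu'$, where $i$ is the spin of the move. The same
holds for $\wedge^kV^*$, with moves applied to $\kappa$.
\end{lemma}

\begin{proof}
We prove the dual statement, with $\nabla$ in place of $\Delta$ and
$[-i]$ in place of $[i]$. Let $\mu$ be the highest weight of
$\nabla(\kappa,\nu)$. By the tensor identity,
$\nabla(\kappa,\nu)\otimes(\wedge^kW)^{[1]}$ is built from the
complexes $\RInd(\mu+l\theta)$, where $\theta$ runs through the
weights of $\wedge^kW$. Passing from $\mu$ to $\mu+l\theta$ adds $l$
to $k$ of the numbers $w_i$. Every inversion of the new sequence is
of the form $w_i<w_j+l$ with $i<j$, so its two entries differ by less
than $l$. We may therefore sort the sequence by adjacent
transpositions, using \eqref{rankone} at each step. If two entries
coincide, the complex is zero. Otherwise it is the dual Weyl module
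given by the move, shifted by the spin. For $V^*$, negate the weights
and reverse the order of the indices.
\end{proof}

By a \emph{tensor module} we mean a tensor product $T$ of exterior
powers of $V^*$ and $W$. Start from the pair $(\lambda,\lambda)$,
where $\lambda$ has at most $\min(m,n)$ rows. For each factor
$\wedge^kV^*$ of $T$ apply a $k$-move to the first partition, and for
each factor $\wedge^kW$ apply one to the second. Let
$c_T(\lambda;\kappa,\nu)$ be the sum of $v^{\text{total spin}}$ over
all such sequences of moves which end at $(\kappa,\nu)$. Here $v$ is
an indeterminate.

\begin{theorem}\label{ext}
Let $T$ and $T'$ be tensor modules. Then
\begin{equation}\label{poincare}
\sum_d\dim\Ext^d_\U(T^{[1]},T'^{[1]})\,v^d
=\sum_{\lambda,\mu,\kappa,\nu}v^{|\lambda|+|\mu|}\,
c_T(\lambda;\kappa,\nu)\,c_{T'}(\mu;\kappa,\nu).
\end{equation}
For all $m'\le m$ and $n'\le n$, the map
\[
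\pi:\Ext^d_\U(T^{[1]},T'^{[1]})\longrightarrow
\Ext^d_{\U'}(\pi T^{[1]},\pi T'^{[1]})
\]
is surjective.
\end{theorem}

\begin{proof}
Fix $d$. Let $C$ be the complex $K(\Gamma^N)\to\dots\to K(\Gamma^0)$
of Lemma \ref{kac}, with $N>d+1$. Put $F=C\otimes T^{[1]}$ and
$F'=(C\otimes T'^{[1]})^\vee$. Tensor modules are self-dual under
$\vee$. Hence the extension group in question is $\Hom(F,F'[d])$ in
the bounded derived category, and the same is true after applying
$\pi$.

By Lemmas \ref{koszul} and \ref{ribbon}, $F$ is built from objects
$K(\kappa,\nu)[i]$. There is one for each $\lambda$ with
$|\lambda|\le N$ and each sequence of moves counted by
$c_T(\lambda;\kappa,\nu)$, and $i$ is $|\lambda|$ plus the total
spin. Let $b$ be the degree of $T$ in $W$. Since
$|\lambda|=|\nu|-lb$ and $l$ is odd,
\[
i\equiv|\lambda|+\sigma(\kappa)+\sigma(\nu)-2\sigma(\lambda)
\equiv|\nu|+\sigma(\kappa)+\sigma(\nu)+b\pmod2 .
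\]
Similarly $F'$ is built from objects $K(\kappa,\nu)^\vee[-j]$, where
$j$ satisfies the same congruence with the degree $b'$ of $T'$ in
place of $b$.

By Lemma \ref{kac}(1), a pair of these building blocks has morphisms
only if their labels agree. The morphisms then form a one dimensional
space in degree $i+j$, and $i+j\equiv b+b'\pmod 2$. So every long
exact sequence which arises in building $F$ and $F'$ breaks up into
short exact sequences. Adding dimensions gives \eqref{poincare}.

By Lemma \ref{kac}(2), the same holds after applying $\pi$. For a
single pair of building blocks the map induced by $\pi$ is
surjective, because the non-zero map
$K(\kappa,\nu)\to K(\kappa,\nu)^\vee$ is non-zero on the highest
weight vector. Surjectivity in general follows by induction from the
short exact sequences.
\end{proof}

\subsection{Large rank}
Now take tensor powers
\begin{equation}\label{type}
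T=V^{*\otimes a}\otimes W^{\otimes b},\qquad
T'=V^{*\otimes a'}\otimes W^{\otimes b'}.
\end{equation}
The space $T^*\otimes T'$ has $a+b'$ \emph{vector slots}, of which
$a$ are copies of $V$ and $b'$ are copies of $W$. It has $a'+b$
\emph{covector slots}, of which $a'$ are copies of $V^*$ and $b$ are
copies of $W^*$.

\begin{definition}
A \emph{diagram} of type $(T,T')$ consists of a bijection between the
vector slots and the covector slots, whose pairs are called strands,
an exponent $k\ge0$ for each strand, and a partition $\tau$. A strand
is \emph{mixed} if it joins $V$ to $W^*$ or $W$ to $V^*$. The degree
of the diagram is twice the sum of $|\tau|$ and the exponents, plus
$l$ times the number of mixed strands.
\end{definition}

\begin{proposition}\label{stable}
Fix $d$ and the type \eqref{type}. If $m$ and $n$ are sufficiently
large, then $\dim\Ext^d_\U(T^{[1]},T'^{[1]})$ is the number of
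diagrams of degree $d$.
\end{proposition}

\begin{proof}
Only partitions of bounded size contribute to the coefficient of
$v^d$ in \eqref{poincare}, so we may drop the restrictions on the
numbers of rows. On the space with the partitions as an orthonormal
basis, let $\cU$ add a ribbon with the weight $v^{\text{spin}}$. Let
$\cD$ be its transpose, and let $\mathsf{n}\lambda=|\lambda|\lambda$.
These operators satisfy the Heisenberg relation
\[
\cD\cU-\cU\cD=1+v^2+\dots+v^{2(l-1)}
\]
of \cite{KMS, LLT}; see also \cite{La}. Write
$\langle\Phi\rangle=\Tr(v^{2\mathsf{n}}\Phi)$. Since
$|\mu|=|\lambda|+l(a-a')$ in every non-zero term, the right side of
\eqref{poincare} becomes
\[
v^{l(a-a')}\,\langle\cD^a\,\cU^{a'}\cD^{b'}\cU^{b}\rangle .
\]
Cyclicity of the trace gives
$\langle\Phi\cD\rangle=v^{2l}\langle\cD\Phi\rangle$ and
$\langle\cU\Phi\rangle=v^{2l}\langle\Phi\cU\rangle$. In particular
$\langle\cD\Phi\rangle=\langle[\cD,\Phi]\rangle/(1-v^{2l})$. Thus a
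leftmost $\cD$ can be cancelled against each $\cU$ in turn, with the
factor $1/(1-v^2)$.

Cancel the first $a$ operators $\cD$ in this way. Next move the
surviving factors of $\cU^{a'}$ to the right end, at the cost of
$v^{2l}$ each, and cancel $\cD^{b'}$. The result is a sum over the
bijections between vector and covector slots, multiplied by
$\langle1\rangle=\prod_{k\ge1}(1-v^{2k})^{-1}$. Suppose that a
bijection has $i$ strands from $V$ to $W^*$ and $j$ strands from $W$
to $V^*$. Then $a-a'=i-j$, and its contribution is
\[
v^{l(i-j)+2lj}(1-v^2)^{-(a+b')}=v^{l(i+j)}(1-v^2)^{-(a+b')}.
\]
The total is the generating function of the diagrams.
\end{proof}

\section{The Ginzburg-Kumar Theorem for the General Linear
Supergroup}\label{GKT}

We assume that $m\ge n$, and put $h=m-n$. The case $m<n$ is treated
in the same way with $V$ and $W$ interchanged.

\subsection{Restriction to commuting subalgebras}
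For $\gl_{1|1}$, the block of $\uu$ containing the trivial module is
the smash product of an exterior algebra on two generators, of
opposite weights, with the functions on $\Z/l\Z$. Hence $H_{1,1}$ is
the ring of invariants of $\Z/l\Z$ in a polynomial ring on two
generators of degree one. That is,
\[
H_{1,1}=\kk[t,\alpha,\beta]/(\alpha\beta-t^l).
\]
Here $t$ has degree $2$ and weight $0$, while $\alpha$ and $\beta$
have degree $l$ and weights $l(\epsilon_1-\epsilon_2)$ and
$l(\epsilon_2-\epsilon_1)$.

By (b), the small algebra of $\gl_h$ on the first $h$ indices and the
small algebras $\uu_j$ of $\gl_{1|1}$ on the indices $j^-,j^+$
super-commute with each other in $\uu$. Restriction and the K\"unneth
formula give a homomorphism
\[
\rho:H\longrightarrow H_{h,0}\otimes H_{1,1}^{\otimes n},
\]
which preserves weights. Write $t_j,\alpha_j,\beta_j$ for the
generators of the $j$-th copy of $H_{1,1}$. Note that
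$H_{1,1}^{\otimes n}$ is a domain.

\begin{lemma}\label{AB}
Let $n\ge1$. There are covariants $A$ and $B$ of degree $l$, with
values in $\Hom(V,W)$ and $\Hom(W,V)$, with the following property.
The only non-zero entries of $\rho(A)$ and $\rho(B)$ are in the
positions $(j^+,j^-)$ and $(j^-,j^+)$ respectively, and they are
non-zero multiples of $\alpha_j$ and $\beta_j$. In case (M) these
multiples do not depend on $j$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{ext} with $m'=n'=1$, $T=\kk$ and
$T'=V^*\otimes W$. It gives a covariant $A$ whose entry $A_{m+1,m}$
restricts to $\alpha_1$ on $\uu_1$. The entry $A_{ba}$ has weight
$l(\epsilon_a-\epsilon_b)$. By weight and degree, $\rho(A_{ba})$ is a
multiple of $\alpha_j$ if $(b,a)=(j^+,j^-)$, and is zero in all other
positions. In (M), conjugation by permutation matrices shows that the
multiples are equal.

In (Q) we must show that they are all non-zero. Let $\Lambda_-^+$ and
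$\uu^+$ denote the augmentation ideals, and let $P_\bullet$ be the
resolution from the proof of Lemma \ref{LHS}. By (a) it is projective
over $\Lambda_-$. The restriction map $H\to H^*(\Lambda_-,\C)$ is
therefore induced by the map
$P_\bullet/\Lambda_-^+P_\bullet\to P_\bullet/\uu^+P_\bullet$. This is
a map of complexes of $\U_0$-modules, since $\U_0\Lambda_-^+$ and
$\Lambda_-^+\U_0$ are both the part of $\U_-$ of positive level. So
the kernel of the restriction map is $G_0$-stable.

The entries of $A$ span a simple $G_0$-module, and $A_{m+1,m}$ is not
in this kernel. Hence no entry is in the kernel. A multiple of
$\epsilon_a-\epsilon_b$ can be written as a sum of odd positive roots
in only one way. So in such weights the cobar complex of $\Lambda_-$
coincides with that of the subalgebra $\C\oplus\C E_{ba}$. Thus
$A_{ba}$ restricts non-trivially to this subalgebra, which lies in
$\uu_j$ when $(b,a)=(j^+,j^-)$. The argument for $B$ is the same,
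with $T$ and $T'$ interchanged and $\Lambda_+$ in place of
$\Lambda_-$.
\end{proof}

\begin{lemma}\label{omega}
In case (Q) there is a linear map $\omega:\C^{m+n}\to H^2$ with image
in the zero weight space. It is compatible with restriction to the
subalgebras considered above, and its kernel consists of the constant
vectors.
\end{lemma}

\begin{proof}
For $\eta\in\C^{m+n}$, specialize $\hat\uu$ by
$K_a^l\mapsto1+l\eta_a\varepsilon$, where $\varepsilon^2=0$. By (c)
this is a flat deformation of $\uu$, and it is graded by the root
lattice. Let $\omega(\eta)\in\Ext^2_\uu(\C,\C)$ be the obstruction to
deforming the trivial module along with it. This class is linear in
$\eta$, has weight zero and is natural with respect to subalgebras.
In a deformation of the trivial module the root vectors act by zero,
and $K_a$ acts by $1+\eta_a\varepsilon$. By the relation for the
super-commutator of $E_{a,a+1}$ and $E_{a+1,a}$, this defines a
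module if and only if $\eta_a=\eta_{a+1}$ for all $a$.
\end{proof}

In case (Q) we normalize $t$ so that $t=\omega(1,0)$ in $H_{1,1}$.
Since $H_{1,1}^1=0$, we then have
\begin{equation}\label{rhoomega}
\rho\,\omega(\eta)=\omega(\eta_1,\dots,\eta_h)
+\sum_{j=1}^n(\eta_{j^-}-\eta_{j^+})\,t_j .
\end{equation}

Covariants $x,y$ of degree $2$ and $A,B$ of degree $l$ have commuting
entries. They therefore define a $G_0$-equivariant homomorphism
$\phi:\cP\to H$.

\begin{lemma}\label{detect}
Suppose that $A$ and $B$ have the property stated in Lemma \ref{AB},
and that $\rho(x)$ and $\rho(y)$ have the block form of $Y$. Suppose
that their entries at $j^-$ and $j^+$ are the same non-zero multiple
of $t_j$, and that $\rho(AB)=\rho(y^l)$. Suppose finally that the
$h\times h$ block of $\rho(x)$ has entries in $H_{h,0}$, and that
every polynomial which vanishes on this block vanishes on $\cN_h$.
Then $\ker\phi\subset J$.
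\end{lemma}

\begin{proof}
The map $\rho\phi$ factors through the restriction map
$\cP\to\kk[\gl_h]\otimes R_{1,1}^{\otimes n}$. The second factor is
the tensor product of a map $\kk[\gl_h]\to H_{h,0}$ with isomorphisms
$R_{1,1}\to H_{1,1}$. Hence every element of $\ker\phi$ vanishes on
$Y$. As $\ker\phi$ is $G_0$-stable, it vanishes on $G_0Y$. The claim
follows from Lemma \ref{dense} and Proposition \ref{slice}.
\end{proof}

\subsection{A special case: equal and large ranks}
In this subsection we are in case (Q), and $m=n=r$.

\begin{lemma}\label{degree2}
For $r\ge2$ we have $H^2\cong\fsl(V)\oplus\fsl(W)\oplus\C$. The
$\GL(W)$-invariant classes of weight zero in $H^2$ are the
$\omega(\eta)$ with $\eta$ supported on the indices of $V$, and
$\rho$ maps them isomorphically onto the span of $t_1,\dots,t_r$. The
same holds with $V$ and $W$ interchanged.
\end{lemma}

\begin{proof}
Every simple $G_0$-module occurs in $T\otimes T'^*$ for some type
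\eqref{type}. Fix such a type, and pass to a rank $\tilde r$ which is
large compared with it. There are $a!\,b!\,(a+b+1)$ diagrams of degree
$2$ if $(a,b)=(a',b')$, and none otherwise. Apply Proposition
\ref{stable} to the types with $a+b\le1$. It shows that
$H^2_{\tilde r,\tilde r}$ contains a submodule
$Q=\fsl(\tilde V)\oplus\fsl(\tilde W)\oplus\C$. By classical
invariant theory, the dimension of $\Hom(T,T'\otimes Q)$ already
equals the number of diagrams. So all covariants of degree $2$ and of
our type have their entries in $Q$.

By the surjectivity in Theorem \ref{ext}, every isotypic component of
$H^2$ thus lies in $\res Q$ for a suitable $\tilde r$. The part of $Q$
of outer weight zero is the sum of $\fsl(V)$, $\fsl(W)$ and trivial
modules. By \eqref{poincare} the invariants in $H^2$ form a line.
Hence $H^2$ is a summand of $\fsl(V)\oplus\fsl(W)\oplus\C$. The rank
$2r-1$ of $\omega$ forces equality, and it forces $\omega$ to map
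onto the zero weight space.

If $\omega(\eta)$ is $\GL(W)$-invariant, it restricts to an invariant
in $H^2_{0,r}$. There are no non-zero such invariants, by
\eqref{poincare}. So $\eta$ is constant on the indices of $W$, and we
may take this constant to be zero. The invariant classes of weight
zero form a space of dimension $r$, so all such $\eta$ occur. The
assertion about $\rho$ follows from \eqref{rhoomega}.
\end{proof}

Given covariants $x,y,A,B$, we turn a diagram into a covariant as
follows. A strand with exponent $k$ is replaced by $x^k$, $y^k$,
$Ax^k$ or $x^kB$, according to its ends. The tensor product of these
matrices is multiplied by $\prod_i\tr x^{\tau_i}$.

\begin{proposition}\label{generators}
Fix $d_0\ge2l$ and a finite set of types \eqref{type}. For all
sufficiently large $r$ there are covariants $x,y,A,B$ with the
following properties.
\begin{enumerate}
\item In degrees $\le d_0$, the diagrams form a basis of the
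covariants of each of the given types.
\item The four matrix equations in \eqref{relations} hold, and
$\tr x^k=\tr y^k$ for $2k\le d_0$.
\item $A$ and $B$ have the property stated in Lemma \ref{AB}. The
diagonal entry of $x$ or $y$ with index $a$ is a non-zero multiple of
$\omega(\epsilon_a)$, where $\epsilon_a$ is the $a$-th unit vector.
Moreover $\rho(x_{j^-j^-})=\rho(y_{j^+j^+})$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge the set of types so that it contains all types with at most
one strand. Take $A$ and $B$ from Lemma \ref{AB}. Choose a covariant
$x$ whose entries span $\fsl(V)\oplus\C\subset H^2$, a covariant $y$
whose entries span $\fsl(W)\oplus\C$, and a non-zero invariant
$e\in H^2$. The matrices $\rho(x)$ and $\rho(y)$ are diagonal, by
their weights. Let $s_j$ and $s'_j$ be their entries at $j^-$ and
$j^+$. By Lemma \ref{degree2}, each of the families $(s_j)$ and
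$(s_j')$ is a basis of the span of the $t_j$, and $\rho(e)\ne0$.

There are two diagrams of degree $l+2$ with values in $\Hom(V,W)$. By
Proposition \ref{stable} there is therefore a non-trivial relation
$c_1Ax+c_2yA+c_3eA=0$. Applying $\rho$ gives
\[
c_1s_j+c_2s_j'+c_3\rho(e)=0\qquad\text{for all }j.
\]
If $c_2=0$, the independence of the $s_j$ gives $c_1=0$ and then
$c_3=0$. So $c_2\ne0$, and likewise $c_1\ne0$. After replacing $y$ by
$-(c_2y+c_3e)/c_1$ we have $s_j'=s_j$ for all $j$.

We claim that the images of the diagrams under $\rho$ are linearly
independent. Fix a bijection with $g$ strands. Consider the matrix
entry in which both ends of the $i$-th strand carry the index $i^-$
or $i^+$, whichever is appropriate. A diagram with a different
bijection contributes zero to this entry. A diagram with the given
bijection contributes a fixed non-zero multiple of a product of
$\alpha_i$'s and $\beta_i$'s, times
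\[
s_1^{k_1}\cdots s_g^{k_g}\prod_ip_{\tau_i},\qquad
p_k=s_1^k+\dots+s_r^k .
\]
For $r\ge g+d_0$ the elements $s_1,\dots,s_g,p_1,\dots,p_{d_0}$ are
algebraically independent. This proves the claim. By Proposition
\ref{stable}, the diagrams form a basis. It also follows that $\rho$
is injective on the covariants of the given types in degrees
$\le d_0$.

In particular $BA=f(x;\tr x,\tr x^2,\dots)$ for some polynomial $f$.
Applying $\rho$ gives
\[
\gamma_jt_j^l=f(s_j;p_1,p_2,\dots),\qquad\gamma_j\in\C^\times .
\]
Regard $t_1$ as a linear form in the $s_j$. Its $l$-th power is
symmetric in $s_2,\dots,s_r$. A transposition of these variables
therefore multiplies $t_1$ by a scalar which is both $\pm1$ and an
$l$-th root of unity, and so is $1$. Hence $t_1=cs_1+c'p_1$ for some
scalars $c,c'$. Permuting the variables gives
$\gamma_1(cs_j+c'p_1)^l=\gamma_jt_j^l$. So $cs_j+c'p_1$ is a non-zero
multiple of $t_j$ for every $j$.

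Now replace $x$, $y$ and $B$ by $cx+c'\tr x$, $cy+c'\tr x$ and
$\gamma_1^{-1}B$. The new $s_j=s'_j$ are non-zero multiples of the
$t_j$, so the proof of (1) still applies. All equations in (2) now
hold after applying $\rho$. By the injectivity of $\rho$ they hold in
$H$. Finally, (3) follows from Lemma \ref{degree2} and
\eqref{rhoomega}.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{main}
Let $\uu$ be the small quantum supergroup of $\gl_{m|n}$ at a
primitive $l$-th root of unity, where $l\ge3$ is odd. Then there is a
$\GL_m\times\GL_n$-equivariant isomorphism of graded algebras
\[
H^*(\uu,\C)\cong R_{m,n}.
\]
\end{theorem}

\begin{proof}
We first construct a surjection $R\to H$. Fix
$d_0\ge2\max(l,m+n)$. The space $H^{\le d_0}$ is finite dimensional,
so it is spanned by the entries of covariants of finitely many types
\eqref{type}. Apply Proposition \ref{generators} to these types, with
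$r\ge m$, and restrict from $\gl_{r|r}$ to $\gl_{m|n}$.

Every entry of $x,y,A,B$ with an outer index restricts to zero.
Indeed, such an entry either has a non-zero outer weight or is a
multiple of $\omega(\epsilon_a)$ with $a$ outer. Hence the
restrictions of the inner blocks, which we again call $x,y,A,B$,
satisfy the four matrix equations. They also satisfy
$\tr x^k=\tr y^k$ for $k\le m+n$, and so
$\det(1-sx)=\det(1-sy)$ by Newton's identities. This gives an
equivariant homomorphism $R\to H$. By Theorem \ref{ext} and
Proposition \ref{generators}(1), it is surjective in degrees
$\le d_0$. Since $d_0$ was arbitrary, $H$ is generated in degrees
$\le l$. Each of these homomorphisms is therefore surjective in all
degrees. Fix one of them.

Next we prove injectivity for $n=0$, so that $h=m$ and
$R=\C[\cN_h]$. Take $T=T'=V^{*\otimes a}$ in \eqref{poincare}. Only
$\lambda=\mu=\emptyset$ occurs. Sort the numbers $h-1,\dots,1,0$ by
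their residues modulo $l$. This identifies a $1$-move with the
addition of a box to an $l$-tuple of partitions whose $j$-th member
has at most $h_j$ rows. By Pieri's rule, the numbers
$c_T(\emptyset;\kappa,\emptyset)|_{v=1}$ are the multiplicities of
the simple $L$-modules in $T$, where $L=\prod_j\GL_{h_j}$. Hence
\[
\dim\Hom_{\GL_h}(T,T\otimes H)=\dim\End_L(T)
=\dim\Hom_{\GL_h}(T,T\otimes R),
\]
where the second equality is \eqref{richardson}. Every simple
constituent of $R$ occurs in $T\otimes T^*$ for some $a$. So the
surjection $R\to H$ is an isomorphism.

Now let $n$ be arbitrary. We check the hypotheses of Lemma
\ref{detect}. The subalgebras $\uu_j$, $j\le n$, are the same for
$\gl_{m|n}$ as for $\gl_{r|r}$. Proposition \ref{generators},
equation \eqref{rhoomega} and a comparison of weights therefore give
all the hypotheses except the last. The $h\times h$ block of
$\rho(x)$ is a covariant of degree $2$ in $H_{h,0}\cong\C[\cN_h]$. It
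is thus a scalar multiple of the generic matrix. If $h\ge2$, the
scalar is non-zero because $\omega(\epsilon_1)\ne0$ in $H_{h,0}$. If
$h\le1$, then $\cN_h$ is a point. So the last hypothesis holds as
well, and Lemma \ref{detect} shows that $R\to H$ is injective.
\end{proof}

\subsection{The Frobenius kernel}

\begin{theorem}\label{modular}
Let $\kk$ be an algebraically closed field of characteristic $p\ge3$,
and let $G_1$ be the first Frobenius kernel of $\GL(m|n)$. Then there
is a $\GL_m\times\GL_n$-equivariant isomorphism of graded algebras
\[
H^*(G_1,\kk)\cong R_{m,n},
\]
where $R_{m,n}$ is formed over $\kk$ with $l=p$.
\end{theorem}

\begin{proof}
We are in case (M). Call a $G_0$-module \emph{mixed} if it has the
form $T\otimes T'^*$ with $T$ and $T'$ tensor modules. Mixed modules
are tilting, and every indecomposable tilting module is a summand of
one. The right side of \eqref{poincare} is the same in (M) as in (Q)
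with $l=p$. Hence Theorem \ref{main} and Lemma \ref{goodfilt}(1) give
\begin{equation}\label{samedim}
\dim\Ext^d_\U(T^{[1]},\kk)=\dim\Hom_{G_0}(T,R^d)
\end{equation}
for every mixed module $T$.

We shall also use that every finite dimensional $G_0$-module $Q$ is a
quotient of a tilting module. Indeed, let $\mathrm{St}$ be a
sufficiently large Steinberg module. By the tensor identity and
Kempf's theorem, $\mathrm{St}\otimes Q$ and its dual have good
filtrations. So $\mathrm{St}^*\otimes\mathrm{St}\otimes Q$ is tilting,
and it maps onto $Q$. Consequently $Q=0$ if $\Hom_{G_0}(T,Q)=0$ for
all mixed $T$.

The Hochschild map, from the Frobenius twist of
$(\gl_m\oplus\gl_n)^*$ to $H^2$, defines covariants $x$ and $y$
\cite{Dr13}. It is the analogue of $\omega$. It sends a linear form to
the obstruction to deforming the trivial module in the direction of
that $p$-character, and it is natural with respect to restricted
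subalgebras. For $\gl_{1|1}$ its kernel is spanned by the supertrace,
so there $x=y$ is a non-zero multiple of $t$. For $\gl_h$, the zero
set of the kernel of $\kk[x]\to H_{h,0}$ is $\cN_h$, by Jantzen
\cite{Ja86}. Take $A$ and $B$ from Lemma \ref{AB}, and scale $B$ so
that $\rho(AB)=\rho(y^p)$. Lemma \ref{detect} then gives
$\ker\phi\subset J$. Thus the quotient map $\cP\to R$ factors as
\[
\cP\longrightarrow\phi(\cP)\stackrel{\psi}{\longrightarrow}R .
\]

We prove by induction on $d$ that $\phi(J^d)=0$ and
$\phi(\cP^d)=H^d$. Assume this in all degrees $j<d$. Then
$H^j\cong R^j$ has a good filtration for $j<d$. For mixed $T$, the
spectral sequence of Lemma \ref{LHS} therefore gives
$\Ext^d_\U(T^{[1]},\kk)=\Hom_{G_0}(T,H^d)$. By \eqref{samedim},
\begin{equation}\label{samedim2}
\dim\Hom_{G_0}(T,H^d)=\dim\Hom_{G_0}(T,R^d).
\end{equation}

Let $T$ be one of the five modules in Lemma \ref{goodfilt}(2). By
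that lemma, $\psi$ maps $\Hom_{G_0}(T,\phi(\cP^d))$ onto
$\Hom_{G_0}(T,R^d)$. By \eqref{samedim2} this map is bijective. Each
defining relation of degree $d$ in \eqref{relations} gives an element
of its kernel, for one of these $T$, and so vanishes in $H$. The
relations of lower degree vanish by induction. Hence $\phi(J^d)=0$,
and $\phi$ embeds $R^d$ in $H^d$.

For every mixed $T$ we have $\Ext^1_{G_0}(T,R^d)=0$. So
\eqref{samedim2} implies $\Hom_{G_0}(T,H^d/R^d)=0$. Therefore
$H^d=R^d$, and the induction is complete.
\end{proof}

\begin{corollary}
In both settings, $H^*(\uu,\kk)$ is a commutative normal domain. Its
spectrum is the slice $\cS\cap\cN_{m+(l-1)n}$, whose points are the
solutions of
\[
Ax=yA,\qquad xB=By,\qquad BA=x^l,\qquad AB=y^l .
\]
If $|m-n|=il+j$ with $0\le j<l$, then its Krull dimension is
\[
m^2+n^2-j(i+1)^2-(l-j)i^2 .
\]
\end{corollary}

\begin{proof}
Combine Theorems \ref{main} and \ref{modular} with Proposition
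\ref{slice} and Lemma \ref{dense}. Over a field, the four equations
imply the fifth relation in \eqref{relations}. Indeed, for each
non-zero eigenvalue, $A$ maps the generalized eigenspace of $x$
isomorphically onto that of $y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABW} K. Akin, D. A. Buchsbaum and J. Weyman, \emph{Schur
functors and Schur complexes}, Adv. Math. 44 (1982), 207--278.

\bibitem{AJ} H. H. Andersen and J. C. Jantzen, \emph{Cohomology of
induced representations for algebraic groups}, Math. Ann. 269 (1984),
487--525.

\bibitem{APW} H. H. Andersen, P. Polo and K. Wen,
\emph{Representations of quantum algebras}, Invent. Math. 104 (1991),
1--59; \emph{Injective modules for quantum algebras}, Amer. J. Math.
114 (1992), 571--604.

\bibitem{AAPW} N. Andruskiewitsch, I. Angiono, J. Pevtsova and S.
Witherspoon, \emph{Cohomology rings of finite-dimensional pointed
Hopf algebras over abelian groups}, Res. Math. Sci. 9 (2022).

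\bibitem{BNPP} C. P. Bendel, D. K. Nakano, B. J. Parshall and C.
Pillen, \emph{Cohomology for quantum groups via the geometry of the
nullcone}, Mem. Amer. Math. Soc. 229 (2014), no. 1077.

\bibitem{BoK} W. Borho and H. Kraft, \emph{\"Uber Bahnen und deren
Deformationen bei linearen Aktionen reduktiver Gruppen}, Comment.
Math. Helv. 54 (1979), 61--104.

\bibitem{BrK} J. Brundan and J. Kujawa, \emph{A new proof of the
Mullineux conjecture}, J. Algebraic Combin. 18 (2003), 13--39.

\bibitem{CKL} S.-J. Cheng, J.-H. Kwon and N. Lam, \emph{A BGG-type
resolution for tensor modules over general linear superalgebra},
Lett. Math. Phys. 84 (2008), 75--87.

\bibitem{CPS} E. Cline, B. Parshall and L. Scott, \emph{Abstract
Kazhdan-Lusztig theories}, T\^ohoku Math. J. 45 (1993), 511--534.

\bibitem{Do90} S. Donkin, \emph{The normality of closures of
conjugacy classes of matrices}, Invent. Math. 101 (1990), 717--736.

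\bibitem{Do98} S. Donkin, \emph{The $q$-Schur algebra}, London Math.
Soc. Lecture Note Ser. 253, Cambridge Univ. Press, 1998.

\bibitem{Dr13} C. M. Drupieski, \emph{Cohomological finite generation
for restricted Lie superalgebras and finite supergroup schemes},
Represent. Theory 17 (2013), 469--507.

\bibitem{Dr16} C. M. Drupieski, \emph{Cohomological finite-generation
for finite supergroup schemes}, Adv. Math. 288 (2016), 1360--1432.

\bibitem{DK} C. M. Drupieski and J. R. Kujawa, \emph{Graded analogues
of one-parameter subgroups and applications to the cohomology of
$GL_{m|n(r)}$}, Adv. Math. 348 (2019), 277--352.

\bibitem{ElK} H. El Turkey and J. R. Kujawa, \emph{Presenting Schur
superalgebras}, Pacific J. Math. 262 (2013), 285--316.

\bibitem{FFSS} V. Franjou, E. M. Friedlander, A. Scorichenko and A.
Suslin, \emph{General linear and functor cohomology over finite
fields}, Ann. of Math. 150 (1999), 663--728.

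\bibitem{FP} E. M. Friedlander and B. J. Parshall, \emph{Cohomology
of Lie algebras and algebraic groups}, Amer. J. Math. 108 (1986),
235--253.

\bibitem{GK} V. Ginzburg and S. Kumar, \emph{Cohomology of quantum
groups at roots of unity}, Duke Math. J. 69 (1993), 179--198.

\bibitem{GN} N. Grantcharov and D. K. Nakano, \emph{Cohomology and
representation theory for Lie superalgebras}, arXiv:2610.25642.

\bibitem{HH} M. Hashimoto and T. Hayashi, \emph{Quantum multilinear
algebra}, T\^ohoku Math. J. 44 (1992), 471--521.

\bibitem{He} I. Heckenberger, \emph{Lusztig isomorphisms for
Drinfel'd doubles of bosonizations of Nichols algebras of diagonal
type}, J. Algebra 323 (2010), 2130--2182.

\bibitem{Ja86} J. C. Jantzen, \emph{Kohomologie von $p$-Lie-Algebren
und nilpotente Elemente}, Abh. Math. Sem. Univ. Hamburg 56 (1986),
191--219.

\bibitem{Ja} J. C. Jantzen, \emph{Representations of algebraic
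groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{KMS} M. Kashiwara, T. Miwa and E. Stern, \emph{Decomposition
of $q$-deformed Fock spaces}, Selecta Math. 1 (1995), 787--805.

\bibitem{KP} H. Kraft and C. Procesi, \emph{Closures of conjugacy
classes of matrices are normal}, Invent. Math. 53 (1979), 227--247.

\bibitem{La} T. Lam, \emph{Ribbon tableaux and the Heisenberg
algebra}, Math. Z. 250 (2005), 685--710.

\bibitem{LLT} A. Lascoux, B. Leclerc and J.-Y. Thibon, \emph{Ribbon
tableaux, Hall-Littlewood functions, quantum affine algebras, and
unipotent varieties}, J. Math. Phys. 38 (1997), 1041--1068.

\bibitem{LT} B. Leclerc and J.-Y. Thibon, \emph{Littlewood-Richardson
coefficients and Kazhdan-Lusztig polynomials}, Adv. Stud. Pure Math.
28 (2000), 155--220.

\bibitem{MV} I. Mirkovi\'c and M. Vybornov, \emph{On quiver varieties
and affine Grassmannians of type $A$}, C. R. Math. Acad. Sci. Paris
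336 (2003), 207--212.

\bibitem{MWY} D. Muthiah, A. Weekes and O. Yacobi, \emph{On a
conjecture of Pappas and Rapoport about the standard local model for
$GL_d$}, J. Reine Angew. Math. 772 (2021), 175--185.

\bibitem{PW} B. Parshall and J.-P. Wang, \emph{Quantum linear
groups}, Mem. Amer. Math. Soc. 89 (1991), no. 439.

\bibitem{Ra} D. E. Radford, \emph{The structure of Hopf algebras with
a projection}, J. Algebra 92 (1985), 322--347.

\bibitem{TY} R. Travkin and R. Yang, \emph{Iwahori Gaiotto conjecture
for cotangent type}, arXiv:2610.08243.

\bibitem{We} J. Weyman, \emph{Two results on equations of nilpotent
orbits}, J. Algebraic Geom. 11 (2002), 791--800.

\bibitem{Z93} R. B. Zhang, \emph{Finite dimensional irreducible
representations of the quantum supergroup $U_q(gl(m/n))$}, J. Math.
Phys. 34 (1993), 1236--1254.

\bibitem{Z04} R. B. Zhang, \emph{Quantum superalgebra representations
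on cohomology groups of non-commutative bundles}, J. Pure Appl.
Algebra 191 (2004), 285--314; arXiv:math/0311097.

\end{thebibliography}

\end{document}
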